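\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\cal A}}\newcommand{\cB}{{\cal B}}\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}\newcommand{\cM}{{\cal M}}\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}\newcommand{\cT}{{\cal T}}\newcommand{\cW}{{\cal W}}
\newcommand{\cX}{{\cal X}}\newcommand{\cY}{{\cal Y}}
\newcommand{\A}{\mathbb{A}}\newcommand{\LL}{\mathbb{L}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qlb}{\bar{\mathbb{Q}}_\ell}
\newcommand{\Sht}{\on{Sht}}\newcommand{\Fr}{\on{Fr}}\newcommand{\DM}{\on{DM}}
\newcommand{\Pic}{\on{Pic}}\newcommand{\Hom}{\on{Hom}}\newcommand{\GL}{\on{GL}}
\newcommand{\SL}{\on{SL}}\newcommand{\PGL}{\on{PGL}}\newcommand{\spe}{\on{sp}}
\renewcommand{\H}{\on{H}}
\newcommand{\<}{\langle}\renewcommand{\>}{\rangle}
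\newtheorem{Th}{Theorem}\newtheorem{Pp}{Proposition}\newtheorem{Lm}{Lemma}
\theoremstyle{definition}\newtheorem{Def}{Definition}
\theoremstyle{remark}\newtheorem{Rem}{Remark}
\newcommand{\Sec}[1]{\bigskip\centerline{\scshape #1}\nopagebreak}
\newcommand{\No}[1]{\par\medskip\noindent #1\ }
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}

\begin{document}
\title{Geometric theta-lifting and algebraic cycles\\ on moduli of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over a global function field, and $\sigma$ its rank two local system, assumed geometrically irreducible. The $\pi$-part of the cohomology of the stack of shtukas with $r$ legs is a multiple of $\sigma^{\boxtimes r}$. We show that the Hecke property of the theta-kernel for the pair $(\on{SO}_4,\on{Sp}_2)$ produces algebraic cycles realizing the isomorphisms $\sigma^{\boxtimes (r+s)}\cong\sigma^{\boxtimes r}\boxtimes\sigma^{\boxtimes s}$. If $\pi$ is special at some place, we deduce that the $\pi$-part comes, by an algebraic correspondence, from a product of $r$ abelian varieties.

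This proves the higher modularity conjecture of Logan and Weinstein: every non-isotrivial elliptic curve is $r$-modular for all even $r$, and for all $r$ if it has a place of split multiplicative reduction. It also proves the Tate conjecture for these cuspidal parts of arbitrary products of stacks of shtukas with non-constant legs. The characteristic and the ramification are arbitrary.
\end{abstract}

\Sec{1. Introduction}

\No{1.1} Lysenko proved in \cite{Ly} that the theta-kernel for $(\on{SO}_{2m},\on{Sp}_{2n})$ intertwines the Hecke functors of the two groups. For functions this is a theorem of Rallis \cite{R}, and it compares Hecke eigenvalues. The geometric statement holds in a family over the curve, so one may ask for more, namely for a comparison of the motives in which the Langlands correspondence is realized. We obtain such a comparison for $(\on{SO}_4,\on{Sp}_2)$. The product of these groups is isogenous to $\SL_2^3$, and the kernel will relate three stacks of rank two shtukas.

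Let $X$ be a curve over a finite field and $\Sht^r\to X^r$ the stack of $\PGL_2$-shtukas with $r$ legs. A cuspidal representation $\pi$ with parameter $\sigma$ contributes $\sigma^{\boxtimes r}$ to the cohomology of its generic fibre. So the Tate conjecture predicts algebraic correspondences
\begin{itemize}
\item[a)] between $\Sht^{r+s}$ and $\Sht^r\times\Sht^s$;
\item[b)] between $\Sht^r$ and $A^r$, if $\sigma$ occurs in $\H^1$ of an abelian scheme $A$ over an open part of $X$.
\end{itemize}
The moduli problems suggest no such cycles. Prediction a) is an analog of Oda's conjecture \cite{O} on the factorization of the motives of Hilbert modular varieties. For an elliptic curve, b) is the higher modularity conjecture of Logan and Weinstein \cite{LW}. We prove a) when $\sigma$ is geometrically irreducible, and b) when $\pi$ has a special local component. The latter condition holds for all non-isotrivial elliptic curves.

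The case $r=1$ of b) is Drinfeld's modular parametrization \cite{D}. Logan and Weinstein proved the case $r=2$ for tame elliptic curves over $\mathbb F_q(t)$ with conductor of degree $4$, and the case $r=3$ for the Legendre curve, using explicit K3 surfaces and Calabi--Yau threefolds. Over number fields, theta-lifting was used by Ichino and Prasanna \cite{IP} to construct Hodge classes realizing the Jacquet--Langlands correspondence.

\No{1.2} That the Frobenius trace of a cohomological correspondence gives a cycle on shtukas is the `sheaf-cycle correspondence' of \cite{FYZ}, \cite{FK} (cf. also \cite{XZ}, \cite{W}). We apply this idea to the Hecke property itself, and we detect the resulting cycles by the creation operators of V.~Lafforgue \cite{L}.

The main point is that the Hecke property is needed only in the Grothendieck group of motives. There it is a short cut-and-paste computation, a geometric form of Eichler's commutation relation, valid with any level structure. Weights turn this identity into a stable isomorphism of relative Chow motives. A partial Frobenius shows that the period we wish to make nonzero is a trace on an endomorphism algebra, and the Krull--Schmidt theorem then produces the required correspondences. This gives a). To pass to b), we let one leg tend to a place where $\pi$ is special. The abelian varieties appear in the Jacobians of the double curves of a semistable reduction.

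\No{1.3} The results are stated in Section~2. Section~3 recalls the classical theta-function, and Section~4 gives its motivic version. The cycles are constructed in Section~5. Section~6 contains the degeneration argument, and Section~7 the applications.

\Sec{2. Main results}

\No{2.1} {\scshape Notation.} Let $k=\mathbb F_q$ have characteristic $p$, and let $\ell\ne p$ be a prime. Let $X$ be a smooth projective geometrically connected curve over $k$ of genus $g_X$, with function field $F$, ad\`eles $\A$, integral ad\`eles $\cO$ and canonical bundle $\Omega$. Write $\Fr$ for the $q$-Frobenius. Cohomology is always that of geometric fibres, with coefficients in $\Qlb$.

Set $G=\PGL_2$. For a nonzero effective divisor $N$ let $U=X-N$, let $K_N\subset G(\A)$ be the principal congruence subgroup, and let $\Pic_N$ classify line bundles trivialized over $N$. Let $\pi$ be a cuspidal representation of $G(\A)$ with $\pi^{K_N}\ne 0$. Its local system $\sigma$ on $U$ is normalized by $\det\sigma=\Qlb(-1)$, so it is pure of weight one. Write $\<\,,\>$ for the pairing $\sigma\otimes\sigma\to\Qlb(-1)$ and for its tensor powers.

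\No{2.2} {\scshape Shtukas.} Let $I=\{1,\ldots,r\}$ with $r$ even. The stack $\Sht_I$ classifies points $x_i\in U$ and chains
$$
\cF_0\dashrightarrow\cF_1\dashrightarrow\cdots\dashrightarrow\cF_r\cong(\on{id}_X\times\Fr)^*\cF_0
$$
of $G$-torsors trivialized over $N$, where the $i$-th arrow is an elementary modification at $x_i$. It is a separated Deligne--Mumford stack, and $\lambda:\Sht_I\to U^I$ is smooth of relative dimension $r$ (\cite{V1}). Over the generic point $\eta_I$ it does not depend on the ordering of $I$, and the Hecke algebra of $K_N$ acts by finite \'etale correspondences. If half of the modifications are declared upper and half lower, then $\Sht_I$ is the quotient by $\Pic_N(k)$ of the corresponding stack for $\GL_2$. Set $V_I=\on{R}^r\!\lambda_!\Qlb$.

\begin{Pp}[V.~Lafforgue--Zhu, Xue]\label{Pcoh}
i) The sheaf $V_I$ is ind-lisse, and its $\pi$-isotypic part is $V_I[\pi]\cong\pi^{K_N}\otimes\sigma^{\boxtimes I}$.\\
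ii) Some element $e_\pi$ of the spherical Hecke algebra away from $N$ acts on $\H^*_c(\Sht_{I,\eta_I})$ as a projector onto the generic stalk of $V_I[\pi]$.
\end{Pp}
\begin{proof}
The first assertion is \cite{X2}. By (\cite{LZ}, Section~2), the generalized eigenspace of $\pi$ in the cuspidal cohomology is $\pi^{K_N}\otimes\sigma^{\boxtimes I}$, placed in the middle degree. By \cite{X1}, the cuspidal cohomology is finite-dimensional, contains all finite-dimensional Hecke submodules, and is the kernel of the constant term map. The spherical Hecke algebra acts on the target of this map through the Satake homomorphism to $\Qlb[\Pic_N(k)]$. This homomorphism is integral and $\sigma$ is irreducible, so some element of its kernel acts by $1$ on $\pi$. Multiply it by the projector onto the generalized eigenspace.
\end{proof}

\begin{Def} Let $S_1,\ldots,S_n$ be smooth separated Deligne--Mumford stacks over a field $K$, and $V_j\subset\H^{r_j}_c(S_j)$ subspaces. A multilinear form on $\prod V_j$ is {\it algebraic} if it is given by integration over a cycle on $(\prod S_j)_{\bar K}$ of dimension $\frac12\sum r_j$ with coefficients in $\Qlb$.
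\end{Def}

If such a form is Galois invariant, one gets a cycle over $K$ by averaging. For a factor $V_I[\pi]$ we may apply $e_\pi$ to the cycle, so that its class lies in the $\pi$-part.

\No{2.3} Let $J_1,J_2,J_3$ be finite sets of even cardinality such that each element of their union $I$ lies in exactly two of them. Applying $\<\,,\>$ at each leg gives the {\it contraction}
$$
\on{con}:\sigma^{\boxtimes J_1}\otimes\sigma^{\boxtimes J_2}\otimes\sigma^{\boxtimes J_3}\to\Qlb(-|I|).
$$

\begin{Th}\label{T1} Assume $\sigma$ geometrically irreducible. For any trilinear form $t$ on $\pi^{K_N}$, the form $t\otimes\on{con}$ on $V_{J_1}[\pi]\times V_{J_2}[\pi]\times V_{J_3}[\pi]$ is algebraic over $\eta_I$.
\end{Th}

For $J_1=J_2\sqcup J_3$ this is prediction a). Call $\pi$ {\it special} if $\pi_\infty$ is a twist of the Steinberg representation for some place $\infty$. Then an open subgroup of the inertia group at $\infty$ acts on $\sigma$ unipotently and nontrivially, so the geometric monodromy group of $\sigma$ is $\SL_2$. By \cite{D}, applied to a quadratic twist of $\pi$, there is an abelian scheme $A$ over $U$ with an embedding $\sigma\subset\H^1(A)$. Fix any such $A$. Then $\sigma^{\boxtimes I}\subset\H^r(A^I)$, where $A^I$ is viewed as an abelian scheme over $U^I$.

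\begin{Th}\label{T2} Assume $\pi$ special and $|I|$ even. For any linear form $t$ on $\pi^{K_N}$, the form $t\otimes\<\,,\>$ on $V_I[\pi]\times\sigma^{\boxtimes I}$ is given by an algebraic cycle on the generic fibre of $\Sht_I\times_{U^I}A^I$.
\end{Th}

Here is the Tate conjecture for these motives. Call a point of $U(K)$ {\it constant} if it is algebraic over $k$.

\begin{Th}\label{T3} Let $\pi_1,\ldots,\pi_n$ be special, $K$ a finitely generated extension of $k$, and $s_j\in U^{I_j}(K)$. Assume that no coordinate of any $s_j$ is constant. Then each multilinear form
$$
V_{I_1}[\pi_1]_{s_1}\times\cdots\times V_{I_n}[\pi_n]_{s_n}\to\Qlb\bigl(-\tfrac12\textstyle\sum|I_j|\bigr)
$$
invariant under an open subgroup of the Galois group of $K$ is algebraic. Constant coordinates may be allowed for those $\pi_j$ which come from elliptic curves. They may be allowed for all $j$ if the Tate conjecture holds for abelian varieties over finite fields.
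\end{Th}

A proof of the last hypothesis is announced in \cite{OA}; we do not use it.

\No{2.4} {\scshape Elliptic curves.} Let $E/F$ be a non-isotrivial elliptic curve of conductor $N$, and $\sigma=\H^1(E)$. Write $\Sht^r(\Gamma_0(N))$ for the stack with $\Gamma_0(N)$-level structure. For $r$ odd and a place $\infty$ of multiplicity one in $N$, one has the stack $\Sht^r(\Gamma_0(N);\infty)$ over $U^r\otimes k(\infty)$. It is defined by composing the Frobenius with the Atkin--Lehner modification at a geometric point above $\infty$ (\cite{YZ}, \cite{LW}).

\begin{Th}\label{T4} 1) For $r$ even let $\cS$ be the generic fibre of $\Sht^r(\Gamma_0(N))$. There is a closed integral substack of dimension $r$ in $\cS\times E^r$ inducing a surjection $\H^r_c(\cS)\to\sigma^{\boxtimes r}$.\\
2) If $r$ is odd and $E$ has split multiplicative reduction at $\infty$, the same holds for $\Sht^r(\Gamma_0(N);\infty)$.
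\end{Th}

\begin{Rem} i) This is $r$-modularity in the sense of \cite{LW}. The text of {\it loc.cit.} asks for a cycle proper over $U^r$. This must be read as proper over the stack of shtukas, since for $r=1$ the curve $\cS$ is affine. For non-split multiplicative reduction our proof gives 2) over the quadratic extension of $k(\infty)$.\\
ii) We prove nothing about the non-cuspidal cohomology, and for non-special $\pi$ we have only Theorem~\ref{T1}.
\end{Rem}

\Sec{3. Classical setting}

\No{3.1} Fix a nontrivial character $\psi$ of $\mathbb F_p$, extended to finite fields by the trace. Embed $\Omega$ in $F$ using a rational differential $\omega$, and set $\psi_\A(b)=\prod_v\psi(\on{Res}_v b\omega)$. Let $W=k^2\otimes k^2$, with the quadratic form $\det$, and
$$
\tilde G=\{(g_1,g_2,g_3)\in\GL_2^3\mid \det g_1\det g_2\det g_3=1\}.
$$
The group $\tilde G(\A)$ acts on the Schwartz space of $W(\A)$ by the Weil representation (\cite{JL}, Section~1). If $g_3=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ then
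\begin{equation}\label{weil}
(g\phi)(t)=|a/d|\;\psi_\A(bd^{-1}\det t)\;\phi\bigl(d^{-1}(g_1\otimes g_2)^{-1}t\bigr),
\end{equation}
and the Weyl element of the third factor acts by the Fourier transform. The function $\Theta(g)=\sum_{t\in W(F)}(g\phi)(t)$ is invariant under $\tilde G(F)Z(\A)$, where $Z$ consists of triples of scalars with product $1$. The following is the lifting of Shimizu \cite{Sh}.

\begin{Lm}\label{Lshim} There are $\phi$ and $f_1,f_2,f_3\in\pi$ such that
$$
\int_{\tilde G(F)Z(\A)\backslash\tilde G(\A)}\Theta(g)f_1(g_1)f_2(g_2)f_3(g_3)\,dg\ne0.
$$
\end{Lm}
\begin{proof}
The kernel of the third projection $\tilde G/Z\to G$ is $H=\on{SO}(W)$. Integrating $\Theta f_1f_2$ over $H(F)\backslash H(\A)$, we get an automorphic function $f$ on $G(\A)$. It is cuspidal, because each $t$ with $\det t=0$ is fixed by a maximal unipotent subgroup of the first factor. Its Whittaker coefficient is
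$$
\int_{G(\A)\backslash H(\A)}\phi(h^{-1}t_1)\,(h_1f_1,h_2f_2)\,dh,\qquad t_1=e_1\otimes e_2-e_2\otimes e_1,
$$
where $(\,,)$ is the bilinear Petersson product. This is nonzero if $(f_1,f_2)\ne0$ and $\phi$ is the characteristic function of a small neighbourhood of $t_1$. By Eichler's commutation relation, $f$ has the Hecke eigenvalues of $\pi$ at almost all places. (This relation is the point count in the proof of Proposition~\ref{PHecke} below, with $x$ a closed point.) So $0\ne f\in\pi$ by strong multiplicity one.
\end{proof}

After a translation by a diagonal element of the third factor, $\phi$ is invariant under $W(\cO)$. So we may and do take $\phi$ to be the characteristic function of a coset $t_0+W(\cO)$. Let $D$ be an effective divisor bounding the poles of $t_0$. Choose $N\ge2D$ such that $f_i\in\pi^{K_N}$.

\No{3.2} Fix a local generator of $\Omega$ at each place, so that $\Omega\in\Pic_N(k)$. Let $\cY$ be the smooth stack classifying triples $\cE=(\cE_1,\cE_2,\cE_3)$ of rank two bundles, trivialized over $N$, such that $\bigotimes\det\cE_i=\Omega$ in $\Pic_N$. Then $\cY(k)=\tilde G(F)\backslash\tilde G(\A)/\tilde K$, where $\tilde K$ is the stabilizer of $(\cO^2,\cO^2,\Omega\oplus\cO)$ with its level structure. This group fixes $\phi$. Indeed, for $g_3$ upper triangular this follows from (\ref{weil}). For $g_3$ lower unipotent it holds because the Fourier transform of $\phi$ is supported on $W\otimes\Omega$. So $\Theta$ is a function on $\cY(k)$.

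Call a line subbundle $\cL\subset\cE_3$ {\it admissible} if $\cL|_N$ is spanned by the first base vector. It exists over any field: lift this vector to a rational section and saturate. Set $\cM=\cE_3/\cL$ and $\cW=\cE_1\otimes\cE_2\otimes\cM$. The level structure splits the extension $\cE_3$ over $N$, so we get a class and a quadratic map
$$
e\in\H^1(X,\cL\cM^{-1}(-N)),\qquad\det:\cW\to\Omega\cM\cL^{-1}.
$$
Let $\cA$ be the affine space, possibly empty, of sections of $\cW(D)$ with polar part $t_0$. Since $N\ge 2D$, Serre duality defines the function $\<e,\det t\>$ on $\cA$. Each pair $(\cE,\cL)$ over $k$ is represented by some $g$ as in (\ref{weil}), and then $e$ is represented by $b/d$. Thus
\begin{equation}\label{theta}
q^{2g_X-2}\,\Theta(\cE)=q^{\deg\cL-\deg\cM}\sum_{t\in\cA(k)}\psi(\<e,\det t\>).
\end{equation}
In particular, the right hand side is independent of $\cL$. The same holds over every finite extension of $k$, with the same $t_0$ and $N$.

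\Sec{4. Motivic model of the theta-kernel}

\No{4.1} Let $\DM(S)$ be the category of constructible Beilinson motives over $S$ with coefficients in $\mathbb Q(\mu_p)\subset\Qlb$. Here $S$ is quasi-projective over a field or over a complete discrete valuation ring. We use the six operations, localization, continuity and the $\ell$-adic realization (\cite{CD1}, \cite{CD2}), together with the following facts.
\begin{itemize}
\item[M1)] (\cite{Bo}, \cite{He}) $\DM(S)$ has a bounded weight structure. The shift $[1]$ raises weights by one, and there are no nonzero maps from weights $\le n$ to weights $>n$. The functors $f^*,f_!$ preserve weights $\le0$, and $f^!,f_*$ preserve weights $\ge0$. The heart $\on{Chow}(S)$ consists of direct summands of finite sums of objects $f_*\mathbf 1(n)[2n]$, where $f:P\to S$ is projective and $P$ is regular.
\item[M2)] (\cite{Bo}) The split Grothendieck group of $\on{Chow}(S)$ is equal to $K_0(\DM(S))$.
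\item[M3)] (\cite{J}) Let $f:P\to S$, $g:Q\to S$ be projective, with $P,Q$ smooth over $k$ and $Q$ connected. Then $\Hom(f_*\mathbf 1,g_*\mathbf 1)=\on{CH}_{\dim Q}(P\times_SQ)\otimes\mathbb Q(\mu_p)$. Composition is that of correspondences, and realization is the cycle class map.
\end{itemize}
Set $\LL=\mathbf 1(-1)[-2]$. Let $\cL_\psi\in\DM(\A^1)$ be the summand of the motive of the Artin--Schreier cover whose trace function is $\psi$. For $\on{pr}:\cB\to S$ and a function $u$ on $\cB$, write $[\cB,u]$ for $\on{pr}_!u^*\cL_\psi$ and for its class in $K_0(\DM(S))$. This class is additive for stratifications, and
\begin{equation}\label{orth}
[\cB\times\A^1,\,u+cv]=[\{v=0\},\,u],
\end{equation}
where $c$ is the coordinate on $\A^1$ and $v$ is a function on $\cB$.

\No{4.2} Given $S\to\cY$ and a family $\cL$ of admissible subbundles, the spaces $\cA$ form an affine $S$-scheme of finite type. Set
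$$
\theta(S)=\LL^{\deg\cL-\deg\cM}\,[\cA,\<e,\det t\>]\in K_0(\DM(S)).
$$

\begin{Lm} The class $\theta(S)$ is independent of $\cL$.
\end{Lm}
\begin{proof}
By noetherian induction we may assume $S$ integral and shrink it. Let $\mathbb G=[\A^1,z^2]$ for $p$ odd, and $\mathbb G=\LL$ for $p=2$. For $p$ odd one has $\mathbb G^{2}\cong[\A^2,zz']\cong\LL$ over $\bar k$. Over an algebraically closed field, complete the squares in the quadratic polynomial $\<e,\det t\>$. For $p=2$, split off hyperbolic planes and replace a remaining term $z^2$ by $z$, which does not change the Artin--Schreier cover. We find that the geometric generic fibre of our motive is zero or $\mathbb G^{j}$ for some $j\in\mathbb Z$.

By Galois descent and continuity, over a smooth dense open subscheme the motive is zero, or is $\mathbb G^j$ tensored with the Artin motive of a finite order character of the fundamental group. By Chebotarev's theorem such a motive is determined by its Frobenius traces over all finite extensions of $k$. These are independent of $\cL$ by (\ref{theta}).
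\end{proof}

Admissible subbundles exist on the strata of a suitable stratification. So $\theta(S)$ is defined for any $S\to\cY$, and it commutes with base change.

Let $\cY^-$ classify a point $x\in U$ and a triple $\cE^-$ as above with $\bigotimes\det\cE_i^-=\Omega(-x)$. For $i=1,2,3$ let $b_i:\cH_i\to\cY^-$ be the $\PP^1$-bundle of upper elementary modifications of $\cE_i^-$ at $x$. The modified triple defines a map $a_i:\cH_i\to\cY$, which is smooth of relative dimension two. The following is our version of the Hecke property (\cite{Ly}, Theorem~2 for $n=1$, $m=2$).

\begin{Pp}\label{PHecke} For any $S\to\cY^-$ the class $b_{i!}\,\theta(S\times_{\cY^-}\cH_i)\in K_0(\DM(S))$ is independent of $i$.
\end{Pp}
\begin{proof}
After stratifying $S$, choose an admissible $\cL^-\subset\cE^-_3$ and bases of the fibres at $x$ adapted to it. Define $\cM^-,\cW^-,e^-$ as before, and set $n=\deg\cL^--\deg\cM^-$. Let $\cB$ be the scheme of sections $t$ of $\cW^-(D+x)$ with polar part $t_0$ along $D$. The polar part of $t$ at $x$ is a $2\times2$ matrix $\bar t$. Let $\cB_0\subset\cB_1\subset\cB$ be given by $\bar t=0$ and by $\det\bar t=0$ respectively. On $\cB_1$ the section $\det t$ of $\Omega\cM^-(\cL^-)^{-1}$ has no pole at $x$, so $u=\<e^-,\det t\>$ is defined there. We claim that each of the three classes equals
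\begin{equation}\label{eichler}
\LL^n[\cB_1,u]+\LL^{n+1}[\cB_0,u].
\end{equation}

{\scshape Case} $i=1$. A modification is given by a line $l$, the space $\cA$ is $\{t\in\cB\mid\bar t\in l\otimes k^2\}$, and $e=e^-$. The scheme of pairs $(l,t)$ maps to $\cB_1$. This map is an isomorphism over $\cB_1-\cB_0$ and a $\PP^1$-bundle over $\cB_0$, whence (\ref{eichler}). The case $i=2$ is symmetric.

{\scshape Case} $i=3$. For one modification we have $\cL=\cL^-(x)$, $\cM=\cM^-$ and $\cA=\cB_0$. It contributes the second term of (\ref{eichler}). The others form an affine line, and for them $\cL=\cL^-$, $\cM=\cM^-(x)$ and $\cA=\cB$. Their classes $e_c$ lift $e^-$ and differ by the class of a simple pole at $x$. For a suitable coordinate $c$ we get $\<e_c,\det t\>=\<e_0,\det t\>+c\det\bar t$. Summing over $c$ gives $\LL^{n-1}\cdot\LL\,[\cB_1,u]$: the locus $\det\bar t\ne0$ contributes zero, and over $\cB_1$ the function is $u$ and does not depend on $c$.
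\end{proof}

Here and in (\ref{orth}), $\{v=0\}$ is understood as a subscheme of $\cB\times\A^1$, which accounts for the factor $\LL$.

\Sec{5. From the Hecke property to algebraic cycles}

\No{5.1} In this section $\sigma$ is geometrically irreducible. Keep $f_i$, $\phi$ from Section~3, and write $f=f_1f_2f_3$ for the resulting function on $\cY(k)$. The instability of a rank two bundle $\cE$ is the maximum of $2\deg\cL-\deg\cE$ over its line subbundles. The cusp forms $f_i$ vanish on bundles of instability $>\mu$ for some $\mu$. By Lemma~\ref{Lshim} there is $d\in\mathbb Z^3$ such that the triples of degree $d$ give a nonzero contribution to the integral of $\Theta f$.

Let $\epsilon_i$ be the standard basis of $\mathbb Z^3$. Let $Y_0\subset\cY^-$ be the locus of degree $d-\epsilon_1$ and instabilities $\le\mu+1$. For $i=1,2,3$ let $Y_i\subset\cY$ be the locus of degree $d-\epsilon_1+\epsilon_i$ and instabilities $\le\mu+2$. It suffices to prove Theorem~\ref{T1} for large $N$, as cycles can be pushed forward to a lower level. So we may assume that all these are smooth quasi-projective schemes (\cite{V1}). Then
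\begin{equation}\label{nonzero}
\sum_{y\in Y_1(k)}\Theta(y)f(y)\ne0.
\end{equation}
From now on $\cH_i$ is restricted to $Y_0$, so we have $Y_0\stackrel{b_i}{\gets}\cH_i\stackrel{a_i}{\to}Y_i$.

By M1) and M2), for $n$ large we can write $\LL^n\theta(Y_i)=[T_i^+]-[T_i^-]$, where $T_i^+\oplus T_i^-$ is a direct summand of the motive of a projective map $P_i\to Y_i$ with $P_i$ smooth over $k$. (Nonnegative powers of $\LL$ are absorbed using projective spaces.) Set $Q_i=P_i\times_{Y_i}\cH_i$. This scheme is smooth over $k$ and projective over $Y_0$. Let $M_i\in\on{Chow}(Y_0)$ be its motive. It has direct summands $M_i^\pm=b_{i*}a_i^*T_i^\pm$. By Proposition~\ref{PHecke} and M2),
\begin{equation}\label{K0}
[M_1^+]-[M_1^-]=[M_2^+]-[M_2^-]=[M_3^+]-[M_3^-]
\end{equation}
in the split Grothendieck group of $\on{Chow}(Y_0)$.

\No{5.2} {\scshape The cycles.} Let $w=(i_0,\ldots,i_r)$ be a word in $\{1,2,3\}$ with $r\ge 1$ and $i_0=i_r=1$. Let $S_w$ be the scheme of collections $(h'_j,h_j)\in\cH_{i_{j-1}}\times_{Y_0}\cH_{i_j}$, $1\le j\le r$, such that
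$$
a(h_j)=a(h'_{j+1})\ \ (j<r),\qquad a(h_r)=\Fr a(h'_1).
$$
Its point is a triple of $\GL_2$-shtukas: at the $j$-th step the bundle number $i_{j-1}$ is lowered at a point $x_j$, and then the bundle number $i_j$ is raised at $x_j$.

Let $\cS_w\to U^r$ be the fibre product of the three corresponding stacks of $G$-shtukas. On the similar product for $\GL_2$ the class of $\bigotimes\det\cE_i$ in $\Pic_N$ is fixed by $\Fr$, so it is locally constant. Let $\tilde\cS_w$ be the open and closed part where the initial triple lies in $\cY$ and has degree $d$. Then $\tilde\cS_w\to\cS_w$ is finite \'etale, and $S_w\subset\tilde\cS_w$ is open. In particular, $S_w$ is smooth of dimension $3r$.

Let $\alpha_j\in\Hom(M_{i_{j-1}},M_{i_j})\otimes\Qlb$, viewed as a cycle on the scheme of pairs $(u_j,v_j)\in Q_{i_{j-1}}\times_{Y_0}Q_{i_j}$. Denote by a bar the projection $Q_i\to P_i$. Take the refined intersection (\cite{Fu}, Chapter~6) of $\alpha_1\times\cdots\times\alpha_r$ with the loci
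\begin{equation}\label{fix}
\bar v_j=\bar u_{j+1}\ \ (j<r),\qquad\bar v_r=\Fr\bar u_1,
\end{equation}
and push it forward under the proper map to $S_w$. This is done on each connected component. Since $\dim Q_i-\dim P_i=2$, the result is a class
$$
Z_w(\alpha_1,\ldots,\alpha_r)\in\on{CH}_{2r}(S_w)\otimes\Qlb.
$$
Choose a representative $Z$, take its closure in $\tilde\cS_w$, and push it to $\cS_w$. Integration along the fibres gives a morphism $\beta_Z$ of sheaves on $U^r$, from the tensor product of the three sheaves $V_J$ to $\Qlb(-r)$.

\No{5.3} {\scshape A test class.} Let all $x_j$ be equal to a geometric generic point $x$ of $U$. For a bundle $\cE$ over $k$ with level structure, let $C_i(\cE)$ classify the following shtukas of the $i$-th type. The chain starts at $\cE$, and all its terms of smaller degree coincide. Its last term is equal to the first one, and is identified with the Frobenius twist of $\cE$ by the $k$-structure. This is an iterated $\PP^1$-bundle, whose dimension is half the number of legs.

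The sum $\sum_\cE f_i(\cE)[C_i(\cE)]$ descends to a compactly supported cycle on the stack of $G$-shtukas. Its class $c_i$ depends Hecke equivariantly on $f_i$, since Hecke correspondences modify bundles away from $x$. (These are the creation operators of \cite{L}.) So $c_i\in f_i\otimes\sigma^{\boxtimes J}\subset V_J[\pi]$.

If $y=(y_1,y_2,y_3)\in Y_1(k)$ and $f(y)\ne0$, then $C_w(y)=\prod C_i(y_i)$ lies in $S_w$ by our choice of $\mu$. The projection formula gives
\begin{equation}\label{test}
\beta_Z(c_1\otimes c_2\otimes c_3)=\sum_{y\in Y_1(k),\ f(y)\ne0}f(y)\deg\bigl(Z_w(\alpha_1,\ldots,\alpha_r)|_{C_w(y)}\bigr).
\end{equation}
For $w=(1,1)$ and $\alpha\in\on{End}(M_1)\otimes\Qlb$ denote this number by $\tau(\alpha)$. The right hand side shows that $\tau(\alpha)$ depends only on the realization of $\alpha$ over $Y_0\otimes\bar k$.

\begin{Lm}\label{Lint} i) For any $w$ the number (\ref{test}) equals $\tau(\alpha_r\circ\cdots\circ\alpha_1)$.\\
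ii) If $\varepsilon$ is an endomorphism of the motive of $P_1$ over $Y_1$, then
$$
\tau(b_{1*}a_1^*\varepsilon)=-2\sum_{y\in Y_1(k)}f(y)\on{tr}(\varepsilon\circ\Fr,\on{R\Gamma}(P_{1,y})).
$$
\end{Lm}
\begin{proof}
i) Let $S'\subset S_w$ be given by $h_j=h'_{j+1}$ for $j<r$. Forgetting these points gives a $(\PP^1)^{r-1}$-bundle $\rho:S'\to S_{(1,1)}$, and $C_w(y)=\rho^{-1}C_{(1,1)}(y)$. So it suffices to show that $\rho_*(Z_w|_{S'})=Z_{(1,1)}(\alpha_r\circ\cdots\circ\alpha_1)$.

The codimension of $S'$ is $2(r-1)$, which is that of the product of the diagonals $\cH_i\to\cH_i\times_{Y_i}\cH_i$ defining it. So restriction to $S'$ is the refined Gysin map for these diagonals, and it commutes with proper push-forward. The diagonal of $Q_i$ factors as
$$
Q_i\to Q_i\times_{P_i}Q_i\to Q_i\times Q_i.
$$
The first arrow is a base change of the above diagonal, and the second is a base change of the diagonal of $P_i$ used in (\ref{fix}). In both cases the codimension is preserved. Thus for $j<r$ we are intersecting with the diagonal of $Q_{i_j}$ and then forgetting this factor. This is the composition of correspondences.

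ii) The cycle $b_{1*}a_1^*\varepsilon$ is the flat pull-back of $\varepsilon$ under $a_1$, placed over the diagonal of $\cH_1\times_{Y_0}\cH_1$. So $Z_{(1,1)}=\sum_y n_y[a_1^{-1}(y)]$, where $n_y$ is the degree of the part over $y$ of the intersection of $\varepsilon$ with the graph of $\Fr$. Local terms commute with proper push-forward, and for the Frobenius they are the traces on the stalks (\cite{V2}, 1.2.5 and 2.1.3). So $n_y$ is the trace in the statement.

The disjoint surfaces $a_1^{-1}(y)$ form the transversal intersection of $S_{(1,1)}$ with the diagonal. Their normal bundle is therefore the relative tangent bundle $\Hom(\cE_1/\cE_1^-,\,\cE_1^-(x)/\cE_1)$ of $b_1$. On the projective line $C_{(1,1)}(y)$, where $\cE_1$ and $x$ are fixed, it has degree $-2$.
\end{proof}

\begin{Lm}\label{Ltrace} If $\tau\ne0$ then $\tau(\alpha\alpha')=\tau(\alpha'\alpha)$ for all $\alpha,\alpha'$.
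\end{Lm}
\begin{proof}
Take $w=(1,1,1)$. The partial Frobenius $\varphi$ of $S_w$ removes the first step and appends its Frobenius twist at the end. It is defined in the same way on $\tilde\cS_w$ and $\cS_w$. It is a universal homeomorphism over the map $\varphi_0:U^2\to U^2$, $(x_1,x_2)\mapsto(x_2,\Fr x_1)$, and it commutes with Hecke correspondences.

\Step1 We have $\varphi_*Z_w(\alpha,\alpha')=q^2Z_w(\alpha',\alpha)$. Indeed, we may assume that the target of $\alpha$ lies over one connected component $P$ of $P_1$, so that $\Fr_*\alpha=q^{\dim P+2}\alpha$. By the projection formula, $q^{\dim P+2}Z_w(\alpha',\alpha)$ is the image under $\varphi_*$ of the class cut on $\alpha\times\alpha'$ by
$$
\Fr\bar v_1=\Fr\bar u_2,\qquad\bar v_2=\Fr\bar u_1.
$$
The pull-back of the diagonal of $P$ under $\Fr\times\Fr$ is $q^{\dim P}$ times the diagonal. So this class is $q^{\dim P}Z_w(\alpha,\alpha')$.

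\Step2 Restrict the morphisms $\beta_Z$ to the local system
$$
\mathcal V=(f_1\otimes f_2\otimes f_3)\otimes\bigl((\sigma\otimes\sigma)\boxtimes(\sigma\otimes\sigma)\bigr)
$$
on $U^2\otimes\bar k$. The space $\Hom(\mathcal V,\Qlb)$ is a line, because $\sigma$ is geometrically irreducible. By Hecke equivariance, $\varphi^*$ induces an isomorphism $\varphi_0^*\mathcal V\cong\mathcal V$. By the projection formula, $\varphi_0^*\beta_{\varphi_*Z}=\deg(\varphi_0)\,\beta_Z\circ\varphi^*$. So on $\mathcal V$ the morphism $\beta_{\varphi_*Z}$ is a multiple of $\beta_Z$, with a factor independent of $Z$.

Evaluate on $c_1\otimes c_2\otimes c_3$. By Step~1 and Lemma~\ref{Lint}, we get $\tau(\alpha\alpha')=c\,\tau(\alpha'\alpha)$ with $c$ independent of $\alpha,\alpha'$. Taking $\alpha'=1$ gives $c=1$.
\end{proof}

\No{5.4} {\it Proof of Theorem~\ref{T1}.}
Replace each space of morphisms in $\on{Chow}(Y_0)$ by the $\Qlb$-span of its realizations over $Y_0\otimes\bar k$, and let $\cC$ be the idempotent completion. Its spaces of morphisms are finite-dimensional, so the Krull--Schmidt theorem holds in $\cC$. For a direct summand $M$ of $M_1$ let $\tau(M)$ be the value of $\tau$ on its projector. By Lemma~\ref{Lint}~ii), (\ref{theta}) and (\ref{nonzero}),
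$$
\tau(M_1^+)-\tau(M_1^-)=-2q^{n+2g_X-2}\sum_{y\in Y_1(k)}\Theta(y)f(y)\ne0.
$$
By Lemma~\ref{Ltrace}, $\tau(M)$ depends only on the isomorphism class of $M$. So there is an indecomposable $M$ with $\tau(M)\ne0$ whose multiplicities in $M_1^+$ and $M_1^-$ differ. By (\ref{K0}), $M$ is also a direct summand of $M_2$ and of $M_3$.

The case $I=\emptyset$ is trivial, so we may assume $J_1\ne\emptyset$. View $I$ as the set of edges of a graph with vertices $1,2,3$, where $J_i$ is the set of edges at $i$. All degrees are even and any two edges meet, so there is an Euler circuit $w$ starting at $1$. The generic fibre of $\cS_w$ is then the product of the stacks $\Sht_{J_i}$ over $\eta_I$.

Let $\alpha_j$ be a cycle lifting the composition $M_{i_{j-1}}\to M\to M_{i_j}$, and let $Z$ represent $Z_w(\alpha_1,\ldots,\alpha_r)$. By Lemma~\ref{Lint}~i), $\beta_Z(c_1\otimes c_2\otimes c_3)=\tau(M)\ne0$. So the restriction of $\beta_Z$ to the local system $\bigotimes V_{J_i}[\pi]$ is nonzero. Since $\sigma$ is geometrically irreducible, it equals $t\otimes\on{con}$ for some $t\ne0$. The Hecke algebra maps onto $\on{End}(\pi^{K_N})$, so by applying Hecke correspondences to $Z$ we obtain every $t$. \qed

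\Sec{6. Degeneration at a special place}

\No{6.1} In this section $\pi$ is special at $\infty$. Galois representations are considered up to restriction to an open subgroup, and we omit Tate twists. Note that $\sigma^{\boxtimes I}$ remains irreducible over any finite extension of $\eta_I$.

\begin{Lm}\label{Lsmall} Let $T$ be a variety of dimension $<r=|I|$ over a finite extension of $\eta_I$. Then $\sigma^{\boxtimes I}$ is not a subquotient of $\H_c^*(T)$ or of its dual.
\end{Lm}
\begin{proof}
By alterations \cite{dJ}, induction on the dimension and Poincar\'e duality, it suffices to consider $\H^j(T)$ with $T$ smooth projective and $j<r$. Choose a discrete valuation centered over $(\infty,\ldots,\infty)\in X^I$. By the local monodromy theorem, $(g-1)^{j+1}=0$ on $\H^j(T)$ for all $g$ in an open subgroup of its inertia group. Some such $g$ acts on $\sigma^{\boxtimes I}$ as a tensor product of $r$ nontrivial unipotent $2\times2$ matrices, and then $(g-1)^r\ne0$ there.
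\end{proof}

Fix $0\ne f\in\pi^{K_N}$, and so a copy of $\sigma^{\boxtimes I}$ in $V_I[\pi]$. It lifts equivariantly to $\H^r_c(\cS^0)$ for a large enough quasi-compact open substack $\cS^0$ of the generic fibre of $\Sht_I$. By \cite{dJ}, over a finite extension there are a smooth projective $S$, a dense open $S^0\subset S$ and a proper surjective generically finite map $S^0\to\cS^0$. We call $S$ a {\it projective model}, and write
$$
\iota:\sigma^{\boxtimes I}\to\H^r_c(\cS^0)\to\H^r_c(S^0)\to\H^r(S).
$$
This map is injective by Lemma~\ref{Lsmall}. Cycles can be lifted from $\cS^0$ to $S^0$, pushed forward, and extended by closure. So a form with this copy of $\sigma^{\boxtimes I}$ among its arguments is algebraic for $\Sht_I$ if and only if it is algebraic for $S$.

\begin{Lm}\label{Liota} If Theorem~\ref{T2} holds for $I$, then $\iota$ is induced by an algebraic correspondence from $A^I$ to $S$.
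\end{Lm}
\begin{proof}
Consider the cup product pairing between $\H^r_c(\Sht_{I,\eta_I})$ and $f\otimes\sigma^{\boxtimes I}$. Spherical Hecke operators for $G$ are self-adjoint, so it factors through $e_\pi$. On $V_I[\pi]$ it has the form $t\otimes\<\,,\>$ by Galois invariance. By Theorem~\ref{T2} and Proposition~\ref{Pcoh}~ii), the natural map $\sigma^{\boxtimes I}\to\H^r(\cS^0)$ is therefore induced by a correspondence from $A^I$. Pull it back to $S^0$ and extend it to $S$. The resulting map differs from $\iota$ by a map to the kernel of $\H^r(S)\to\H^r(S^0)$. The difference vanishes by Lemma~\ref{Lsmall}.
\end{proof}

\No{6.2} We need a variant of T.~Saito's theorem \cite{Sai} on correspondences and weight spectral sequences, allowing a non-proper source. For a variety $f:T\to\on{Spec}K$ set $h_c(T)=f_!\mathbf 1$. If $T'$ is smooth and projective, the morphisms $h_c(T)\to h_c(T')\otimes\LL^m$ are the cycle classes on $T\times T'$ of the appropriate dimension.

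Let $R$ be a complete discrete valuation ring over $k$, with closed point $s$ and generic point $\eta$. Let $\cX$ be quasi-projective over $R$, with a finite cover of $\cX_s$ by closed subschemes. Write $\cX^{(j)}$ for the disjoint union of their $(j+1)$-fold intersections. Let $B(\cX)$ be the fibre of $h_c(\cX_s)\to h_c(\cX^{(0)})$. By Mayer--Vietoris, it is a successive extension of the objects $h_c(\cX^{(j)})[-j]$ with $j\ge1$. So it has weights $\le-1$, and there is a map
$$
\partial:B(\cX)\to h_c(\cX^{(1)})[-1]
$$
whose fibre has weights $\le-2$. On realizations we also have the specialization map
$$
\spe:\H^*(B(\cX))\to\H^*_c(\cX_s)\to\H^*_c(\cX_\eta).
$$

\begin{Lm}\label{Ldeg} Let $\cX'$ be projective and strictly semistable over $R$, with $\cX'_s$ covered by its components. For any $\Gamma:h_c(\cX_\eta)\to h_c(\cX'_\eta)\otimes\LL^m$ there are morphisms of motives
$$
g:B(\cX)\to B(\cX')\otimes\LL^m,\qquad\gamma:h_c(\cX^{(1)})\to h_c(\cX'^{(1)})\otimes\LL^m
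$$
such that $\spe\circ g=\Gamma\circ\spe$ and $\partial\circ g=\gamma\circ\partial$.
\end{Lm}
\begin{proof}
We suppress $\LL^m$, which has weight zero. Let $f,f'$ be the structure maps, and $i,j$ the inclusions of $s,\eta$. By adjunction, $\Gamma$ gives a map
$$
B(\cX)\to i^*f_!\mathbf 1\to i^*j_*j^*f'_*\mathbf 1.
$$
The object $f'_*\mathbf 1$ has weight zero. So the cone $i^!f'_*\mathbf 1[1]$ of $i^*f'_*\mathbf 1\to i^*j_*j^*f'_*\mathbf 1$ has weights $\ge1$. The cone of $B(\cX')\to i^*f'_*\mathbf 1$ has weight zero. Hence the cone of $B(\cX')\to i^*j_*j^*f'_*\mathbf 1$ has weights $\ge0$, and our map lifts to some $g$. Finally, $h_c(\cX'^{(1)})[-1]$ has weight $-1$, so $\partial\circ g$ vanishes on the fibre of $\partial$. This gives $\gamma$.
\end{proof}

\No{6.3} {\it Proof of Theorem~\ref{T2}.} Using Hecke correspondences, it suffices to treat one nonzero $t$. The case $I=\emptyset$ is trivial. In Steps 1--3 we let $I=\{x,y\}$.

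\Step1 Let $R$ be the ring of power series over the function field of $X^2\otimes k(\infty)$ in a uniformizer at $\infty$. It comes with a third leg $z$, which specializes to $\infty$, and $(x,y,z)$ is a generic point of $X^3$. Choose projective models $S_1,S_2,S_3$ for the sets $\{x,y\},\{x,z\},\{y,z\}$. By Theorem~\ref{T1} there is a correspondence
$$
\Gamma:\H^2(S_1)\otimes\H^2(S_2)\to\H^2(S_3)
$$
with the following property. Let $u:\H^2(S_3)\to\sigma_y\otimes\sigma_z$ be the transpose of $\iota$. Then the restriction of $u\circ\Gamma$ to $(\sigma_x\otimes\sigma_y)\otimes(\sigma_x\otimes\sigma_z)$ is the contraction of the two factors $\sigma_x$.

Alter $S_2,S_3$ and replace $R$ by a finite extension. We may then assume that $\Gamma$ is defined over $\eta$, that $S_1$ is defined over a subfield of $R$, and that $S_2,S_3$ have projective strictly semistable models $\cT_2,\cT_3$ (\cite{dJ}). Set $D_i=\cT_i^{(1)}$. These are smooth projective curves over the residue field, which is a finite extension of that of $\eta_I$. Apply Lemma~\ref{Ldeg}, extended $\Qlb$-linearly, to $\cX=S_1\times\cT_2$ and $\cX'=\cT_3$. We get a map $g$ and an algebraic correspondence
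$$
\gamma:\H^2(S_1)\otimes\H^1(D_2)\to\H^1(D_3).
$$

\Step2 Let $l\subset\sigma_z$ be the line fixed by the unipotent monodromy. An open subgroup of the Galois group acts trivially on it. So $\sigma_x\cong\sigma_x\otimes l\subset\H^2(S_2)$ is irreducible of Frobenius weight one. We claim that it lies in $\spe(\H^2(B(\cT_2)))$.

Indeed, for $j\ge1$ the sheaf of nearby cycles $\on{R}^j\!\Psi\Qlb$ has a resolution by the sheaves $\Qlb(-j)$ on closed strata (cf. \cite{Sai}). So the cokernel of $\H^2(\cT_{2,s})\to\H^2(S_2)$ has weights $\ge2$. The cokernel of $\H^2(B(\cT_2))\to\H^2(\cT_{2,s})$ lies in $\H^2(\cT_2^{(0)})$, so it has weight two. The claim follows. Let $Q\subset\H^2(B(\cT_2))$ be the preimage of $\sigma_x\otimes l$, and $\nu:Q\to\sigma_x$ the resulting surjection.

\Step3 Let $c:\sigma_x\otimes\sigma_y\otimes Q\to\sigma_y$ be $\nu$ followed by the contraction. By Step~1 we have $c=u\circ\spe\circ g$, where $\sigma_y$ is identified with $\sigma_y\otimes l$. Let $Q'\subset\H^2(B(\cT_3))$ be the image of $\sigma_x\otimes\sigma_y\otimes Q$ under $g$.

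The kernel of $\partial:\H^2(B(\cT_3))\to\H^1(D_3)$ is a quotient of $\H^0(\cT_3^{(2)})$, so it has no constituent $\sigma_y$. Therefore $u\circ\spe:Q'\to\sigma_y$ factors through $\partial Q'$. Now we use the theorem of Zarhin and Mori (\cite{MB}, Chapter~XII): for abelian varieties over a finitely generated field of characteristic $p$, $\H^1$ is semisimple, and every equivariant map between the $\H^1$ is a linear combination of maps induced by homomorphisms. So our map extends to $v:\H^1(D_3)\to\sigma_y$, and
$$
c=v\circ\gamma\circ(1\otimes\partial).
$$
It follows that $\nu$ factors through $\partial Q\subset\H^1(D_2)$. Choose an equivariant section $\sigma_x\to\partial Q$, and embed $\sigma_y$ in $\H^1(D_3)$ by the transpose of $v$. Then the algebraic form on $\H^2(S_1)\times\H^1(D_2)\times\H^1(D_3)$ given by $\gamma$ restricts to the contraction on $(\sigma_x\otimes\sigma_y)\times\sigma_x\times\sigma_y$. By the same theorem, the two embeddings are induced by correspondences from $A_x$ and $A_y$. This proves the case $|I|=2$.

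\Step4 For $|I|>2$ write $I=I'\sqcup I''$ with both parts nonempty of even cardinality, and choose projective models $S',S''$ for them. Theorem~\ref{T1} for $(I,I',I'')$ gives an algebraic form on $V_I[\pi]\times\H^{|I'|}(S')\times\H^{|I''|}(S'')$ which restricts to $t\otimes\on{con}$. By induction and Lemma~\ref{Liota}, the embeddings $\iota$ for $S'$ and $S''$ come from correspondences with $A^{I'}$ and $A^{I''}$. Since $S',S''$ are proper, we may compose with them. This gives the required cycle. \qed

\Sec{7. Tate classes and elliptic curves}

\No{7.1} {\it Proof of Theorem~\ref{T3}.}
The closure of the cycle of Theorem~\ref{T2} defines a morphism of local systems $V_I[\pi]\otimes\sigma^{\boxtimes I}\to\Qlb(-|I|)$ on $U^I$. It equals $t\otimes\<\,,\>$ generically, hence everywhere. So this form is algebraic in every fibre.

A form as in the theorem is a sum of forms $t_1\otimes\cdots\otimes t_n\otimes\<\cdot,b\>$. Here $b\in\bigotimes_a\sigma_a$ is a Tate class, $a$ runs through all the legs, and $\sigma_a\subset\H^1(A_a)$ denotes the fibre at the leg $a$. It suffices to show that $b$ is algebraic on $\prod A_a$.

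Consider the non-constant legs. The connected geometric monodromy group of the sum of their $\sigma_a$ is a subgroup of a product of copies of $\SL_2$ which maps onto each factor. By Goursat's lemma it is, up to conjugation, a product of diagonally embedded copies of $\SL_2$. Its invariants in the tensor product are therefore spanned by products of invariants in the spaces $\sigma_a\otimes\sigma_{a'}$. Comparing determinants, we see that such an invariant is a Tate class. It is a combination of divisor classes by the theorem of Zarhin and Mori.

Thus $b$ is a sum of products of divisor classes and of Tate classes on the product of the $A_a$ for the constant legs. The latter is an abelian variety over a finite field. If it is a product of elliptic curves, its Tate classes are algebraic by \cite{Sp}. All three assertions follow. \qed

\No{7.2} {\it Proof of Theorem~\ref{T4}.}
1) The $j$-invariant of $E$ has a pole, so the cuspidal representation $\pi$ attached to $E$ is special. Apply Theorem~\ref{T2} with $A=E$ and with $t$ nonzero on the newvector. Average the cycle over the Galois group, and push it to the level $\Gamma_0(N)$. One of its components induces a nonzero equivariant map $\H^r_c(\cS)\to\sigma^{\boxtimes r}$. It is surjective since the target is irreducible.

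2) Let $K$ be the function field of $X^r\otimes k(\infty)$, and $R$ the ring of power series over $K$ in a uniformizer at $\infty$. Let $\cX$ be the stack over $R$ of shtukas with $r+1$ legs and $\Gamma_0(N)$-structure, where the last leg $z$ specializes to $\infty$. At $\infty$ the level structure is a periodic chain of bundles. The elementary modifications of this chain at $z$ form a conic, which degenerates into two lines meeting at the Atkin--Lehner modification. By the local model theorem (\cite{YZ}, \cite{Sal}), $\cX$ is therefore semistable. Its special fibre is the union of two smooth divisors, whose intersection is the generic fibre $\cS$ of $\Sht^r(\Gamma_0(N);\infty)$.

For parahoric level at $\infty$, nearby cycles commute with direct image with compact support (\cite{Sal}, cf. also \cite{EX}). That is, $\H^*_c(\cX_s,\on{R}\!\Psi\Qlb)\cong\H^*_c(\cX_\eta)$. By the Picard--Lefschetz formula, the monodromy operator on $\on{R}\!\Psi\Qlb$ factors through
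$$
(\Qlb)_\cS[-1]\to(\Qlb)_{\cX_s}\to\on{R}\!\Psi\Qlb.
$$
So its image on $\H^{r+1}_c(\cX_\eta)$ is contained in $\spe(\H^r_c(\cS))$. By 1), a cycle $\Gamma$ induces an equivariant surjection $\H_c^{r+1}(\cX_\eta)\to\sigma^{\boxtimes r}\otimes\sigma_z$. The monodromy operator on the target is nonzero, so
$$
\Gamma\circ\spe:\H^r_c(\cS)\to\sigma^{\boxtimes r}\otimes\sigma_z
$$
is nonzero.

This remains true for a large quasi-compact open substack of $\cX$, and for a finite \'etale cover $\cX^0$ of it by a quasi-projective scheme, obtained by adding level structure away from $\infty$. After a totally ramified extension of $R$, the Tate curve $E_z$ has a strictly semistable model $\cT$ whose nodes are $K$-rational. Apply Lemma~\ref{Ldeg} to $\cX^0$ and $E^r_K\times\cT$. For both schemes $\partial$ is an isomorphism, so $\Gamma\circ\spe=\spe\circ\gamma$. Here $\gamma$ is a correspondence from the double locus of $\cX^0$ to the product of $E_K^r$ with the set of nodes.

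Hence for some node the corresponding component of $\gamma$ induces a nonzero map to $\sigma^{\boxtimes r}$. Push it forward to an open part of $\cS\times E^r_K$, take the closure, and conclude as in 1). \qed

\begin{thebibliography}{FYZ}\small
\bibitem[Bo]{Bo} M. Bondarko, Weights for relative motives: relation with mixed complexes of sheaves, IMRN (2014), arXiv:1007.4543.
\bibitem[CD1]{CD1} D.-C. Cisinski, F. D\'eglise, Triangulated categories of mixed motives, Springer, 2019.
\bibitem[CD2]{CD2} D.-C. Cisinski, F. D\'eglise, \'Etale motives, Compos. Math. 152 (2016).
\bibitem[D]{D} V. Drinfeld, Elliptic modules, Mat. Sb. 94 (1974).
\bibitem[dJ]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES 83 (1996).
\bibitem[EX]{EX} A. Eteve, C. Xue, Nearby cycles commute with proper direct image on stacks of shtukas, arXiv:2409.16474.
\bibitem[FK]{FK} T. Feng, A. Khan, Modularity of higher theta series II: Chow group of the generic fiber, arXiv:2403.19711.
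\bibitem[FYZ]{FYZ} T. Feng, Z. Yun, W. Zhang, Modularity of higher theta series I: cohomology of the generic fiber, preprint, 2023.
\bibitem[Fu]{Fu} W. Fulton, Intersection theory, 2nd ed., Springer, 1998.
\bibitem[He]{He} D. H\'ebert, Structure de poids \`a la Bondarko sur les motifs de Beilinson, Compos. Math. 147 (2011).
\bibitem[IP]{IP} A. Ichino, K. Prasanna, Hodge classes and the Jacquet--Langlands correspondence, Forum Math. Pi 11 (2023).
\bibitem[JL]{JL} H. Jacquet, R. Langlands, Automorphic forms on GL(2), Lecture Notes in Math. 114, 1970.
\bibitem[J]{J} F. Jin, Borel--Moore motivic homology and weight structure on mixed motives, Math. Z. 283 (2016).
\bibitem[L]{L} V. Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, J. Amer. Math. Soc. 31 (2018).
\bibitem[LZ]{LZ} V. Lafforgue, X. Zhu, D\'ecomposition au-dessus des param\`etres de Langlands elliptiques, arXiv:1811.07976.
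\bibitem[LW]{LW} A. Logan, J. Weinstein, Higher modularity of elliptic curves over function fields, arXiv:2211.11149.
\bibitem[Ly]{Ly} S. Lysenko, Geometric theta-lifting for the dual pair $\on{SO}_{2m},\on{Sp}_{2n}$, Ann. Sci. \'ENS 44 (2011); corrected version on arXiv.
\bibitem[MB]{MB} L. Moret-Bailly, Pinceaux de vari\'et\'es ab\'eliennes, Ast\'erisque 129 (1985).
\bibitem[O]{O} T. Oda, Periods of Hilbert modular surfaces, Birkh\"auser, 1982.
\bibitem[OA]{OA} OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, September 2026.
\bibitem[R]{R} S. Rallis, Langlands' functoriality and the Weil representation, Amer. J. Math. 104 (1982).
\bibitem[Sai]{Sai} T. Saito, Weight spectral sequences and independence of $\ell$, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Sal]{Sal} A. Salmon, Unipotent nearby cycles and the cohomology of shtukas, Compos. Math. 159 (2023), arXiv:2106.04768.
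\bibitem[Sh]{Sh} H. Shimizu, Theta series and automorphic forms on $\GL_2$, J. Math. Soc. Japan 24 (1972).
\bibitem[Sp]{Sp} M. Spie\ss, Proof of the Tate conjecture for products of elliptic curves over finite fields, Math. Ann. 314 (1999).
\bibitem[V1]{V1} Y. Varshavsky, Moduli spaces of principal $F$-bundles, Selecta Math. 10 (2004).
\bibitem[V2]{V2} Y. Varshavsky, Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara, GAFA 17 (2007).
\bibitem[W]{W} Z. Wang, Special cycle on shtukas and categorical trace, arXiv:2509.05526.
\bibitem[XZ]{XZ} L. Xiao, X. Zhu, Cycles on Shimura varieties via geometric Satake, arXiv:1707.05700.
\bibitem[X1]{X1} C. Xue, Cuspidal cohomology of stacks of shtukas, Compos. Math. 156 (2020).
\bibitem[X2]{X2} C. Xue, Smoothness of cohomology sheaves of stacks of shtukas, arXiv:2012.12833.
\bibitem[YZ]{YZ} Z. Yun, W. Zhang, Shtukas and the Taylor expansion of $L$-functions (II), Ann. of Math. 189 (2019).
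\end{thebibliography}
\end{document}
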